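\documentclass[11pt]{article}
\usepackage{amsmath}
\usepackage{amssymb}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{defi}[theo]{Definition}
\numberwithin{equation}{section}
\newcommand{\A}{\mathcal A}
\newcommand{\C}{\mathcal C}
\newcommand{\D}{\mathcal D}
\newcommand{\E}{\mathcal E}
\newcommand{\Z}{\mathcal Z}
\newcommand{\F}{\mathfrak F}
\newcommand{\one}{\mathbf 1}
\newcommand{\Prob}{\mathbb P}
\newcommand{\Rep}{\operatorname{Rep}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\pf}{\noindent\textbf{Proof}. }
\newcommand{\epf}{$\square$\medskip}

\title{\textbf{A Levi Decomposition for Compact Quantum Groups}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\hrule

\begin{abstract}
Let $G$ be an arbitrary compact quantum group having as a quotient the
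quantum permutation group $S_n^+$ ($n\geq4$), a compact simple Lie group, or
a $q$-deformation of one. In the Morita $2$-category of $\Rep(G)$ we construct
a canonical complement to the copies of this quotient. Together they generate
everything, and commutation relations are the only relations needed between them.
We deduce that a self-normalizing quotient $O_n^+$ or $SU(n)$ is always a free
factor, that the free wreath product construction has a converse, and that
$S_n^+$ is never a proper quotient of a primitive quantum permutation group.
\end{abstract}

\noindent
{\small Keywords: Quantum permutation group, Free wreath product,
$C^*$-tensor category, Levi decomposition.}

\bigskip

\hrule

\section{Introduction}

If a compact Lie group maps onto a connected simple Lie group $K$, then by Levi's
theorem $K$ is a direct factor, up to a finite covering. A compact quantum
group can map onto $K$, or onto Wang's quantum permutation group $S_n^+$
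\cite{Wa}, in many other ways. Among them are the free product \cite{W},
Bichon's free wreath product \cite{Bi}, its amalgamated versions \cite{Fr,FT}
and the graph product \cite{CF}. Each is a free product divided by commutation
relations. The purpose of this paper is to show that, at the level of
representation categories, every extension has this form. Nothing is assumed
about the larger quantum group.

Let $\C$ be any rigid $C^*$-tensor category. As the quotient $SO(4)\to SO(3)$
shows, we need a substitute for finite coverings. We therefore work in the
$2$-category $\mathbf C$ of bimodules over the Q-systems of $\C$. A \emph{Lie
subcategory} of $\mathbf C$ is a full copy of $\Rep(K_q)$, where $K$ is compact,
connected, simple and centerless, and $0<q\leq1$. This includes $\Rep(S_n^+)$
for $n\geq4$. A \emph{Lie object} is a simple object $\pi$ such that
$\pi\otimes\bar\pi$ generates a Lie subcategory. An object $R$ is
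\emph{neutral} if no category Morita equivalent to the one generated by
$R\otimes\bar R$ contains a Lie subcategory. The Levi decomposition consists of
three statements.
\begin{itemize}
\item Tensor products of neutral objects are neutral (Proposition \ref{neutral}).
\item Every simple object is contained in a tensor product of neutral objects
and Lie objects (Theorem \ref{generation}).
\item The morphisms between such products are generated by those of the
neutral part, those of the Lie parts, and commutation isomorphisms
$\pi\otimes N\cong N'\otimes\pi'$ (Theorem \ref{presentation}).
\end{itemize}
Under Tannaka--Krein duality, generating morphisms become defining relations,
so the last statement is a presentation theorem. One may also restrict
attention to the conjugates of a single Lie subcategory. We do not determine
which systems of commutation isomorphisms can occur.

Some consequences can be stated directly for Hopf algebras. Let $\A$ be a CQG
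algebra containing $\mathcal O(O_n^+)$ as a Hopf $*$-subalgebra, with fundamental
corepresentation $u$. Then either some irreducible corepresentation not coming
from $O_n^+$ commutes with $u\otimes u$ in the fusion ring, or
$$\A\cong\mathcal O(O_n^+)*\A_0$$
for a canonical Hopf $*$-subalgebra $\A_0$ (Theorem \ref{amalgam}). The analogous
statement for $S_n^+$ recovers a free wreath product from the fusion rules
(Theorem \ref{wreath}). We also show that $S_n^+$, $n\geq4$, is not a proper
quotient of any primitive quantum permutation group (Theorem \ref{primitive}),
whereas $S_n$ is a quotient of many primitive groups.

The categorical description of free wreath products is due to Lemeux and
Tarrago \cite{LT}, Fima and Pittau \cite{FP}, and Tarrago and Wahl \cite{TW}.
The last paper identifies it with the free composition of Bisch and Jones
\cite{BJ}. The closest classification results concern categories generated by
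prescribed fusion subcategories: see Liu \cite{Li}, Izumi, Morrison and Penneys
\cite{IMP}, and the recent work of He and Liu \cite{HL1,HL2} on Fibonacci
generators. There the generators are given, while here the main difficulty is
to prove that a complement exists. Our results have no analogue for the Fibonacci
category, two copies of which can satisfy a braid relation. Nor do they for
discrete groups: a maximal cyclic subgroup of a closed hyperbolic surface group is
self-normalizing and is not a free factor.

\medskip

Section 2 compares two Lie subcategories by means of a Goursat type lemma, whose
idea comes from Rehren \cite{Re}. Section 3 constructs the neutral part.
Section 4 contains the generation theorem. Its key step is modelled on
Behrstock's inequality for subsurface projections \cite{Be}. The presentation
theorem is proved in Section 5, and Section 6 gives the applications.

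\medskip

We refer to \cite{NT} for compact quantum groups and $C^*$-tensor categories,
and to \cite{BKLR,CHJP} for Q-systems. Tensor units are simple, and Frobenius
reciprocity is used without comment.

\section{Lie subcategories and links}

Fix a rigid $C^*$-tensor category $\C$. The $0$-cells of its Morita
$2$-category $\mathbf C$ are the connected Q-systems of $\C$, and the $1$-cells
are the bimodules. We call them \emph{points} and \emph{objects}. The tensor
product of $X:x\to y$ and $Y:y\to z$ is written $XY$, the conjugate of $X$ is
$\bar X$, and its dimension is $d(X)$. We put $(X,Y)=\dim\Hom(X,Y)$ and write
$X\leq Y$ if $X$ is a subobject of $Y$. A \emph{constituent} is a simple
subobject. A non-invertible simple object has dimension at least $\sqrt2$.

Tensor subcategories are full and closed under sums, subobjects and conjugates.
Let $\E$ be one, at a point $x$. The largest subobject of $B:x\to x$ lying in
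$\E$ is denoted $B_\E$. If $U$ is simple and $U\bar U\in\E$, the subobjects of
the $\bar UEU$, $E\in\E$, form a tensor subcategory $\E^U$. These are the
categories Morita equivalent to $\E$. A simple object $X:x\to y$ is
\emph{$\E$-reduced} if $(X\bar X)_\E=\one$. In that case
\begin{equation}\label{ff}
(EX,E'X)=(E,E')\quad\text{whenever }\bar E'E\in\E .
\end{equation}

\begin{lemm}\label{factor}
Every simple $X:x\to y$ can be written $X\cong UX_0$, where
$U\bar U\cong(X\bar X)_\E$ and $X_0$ is $\E^U$-reduced.
\end{lemm}

\pf The object $(X\bar X)_\E$ is a sub-Q-system of $X\bar X$, so it has the form
$U\bar U$. Being a left module over it, $X$ has the form $UX_0$. Both factors
are simple, and for $E\in\E$ we have
$(\bar UEU,X_0\bar X_0)=(E,X\bar X)=(E,U\bar U)=(\bar UEU,\one)$. \epf

\begin{defi}
A Lie subcategory is a tensor subcategory $\D$, at some point, unitarily
equivalent to $\Rep(K_q)$, where $K$ is a compact connected simple Lie group
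with trivial center and $0<q\leq1$. A $\D$-object is a simple object $\pi$ with
$\pi\bar\pi\in\D$. A non-invertible $\D$-object is called a Lie object.
\end{defi}

For $n\geq4$ we have $\Rep(S_n^+)\simeq\Rep(SO_q(3))$ with $q+q^{-1}=\sqrt n$
\cite{Ba,DV}. The fusion rules show that a Lie subcategory is generated by any
of its non-trivial simple objects, and that none of these is invertible.

Let $\tilde K$ be the universal cover of $K$. Every connected Q-system in
$\Rep(\tilde K_q)$ has the form $V\bar V$ with $V$ irreducible
(\cite[Theorem 4.3]{Go} and \cite[Section 3]{AD}). The simple
$V\bar V$-$W\bar W$-bimodules in $\Rep(K_q)$ are then the $VM\bar W$, with $M$
irreducible of the appropriate central character. Hence, for a $\D$-object
$\pi$, the category $\D^\pi$ is again a copy of $\Rep(K_q)$. Moreover $\pi$ and
any $\D^\pi$-object $\rho$ may be identified with irreducible representations of
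$\tilde K_q$, compatibly with dimensions and with the decomposition of $\pi\rho$.

Let $h$ be the sum of the positive coroots. If $\pi$ has highest weight $\mu$,
its \emph{height} is the integer $|\pi|=\langle\mu,h\rangle$. On $\D$ the height
depends only on the fusion rules \cite{Mc}. In general $2|\pi|$ is the largest
height in $\pi\bar\pi$, so it is independent of our identifications. We have
$|\bar\pi|=|\pi|$, and $|\pi|=0$ exactly when $\pi$ is invertible. The principal
$\mathfrak{sl}_2$ gives $|\pi|<d(\pi)$. The constituents of $\pi\rho$ have height
at most $|\pi|+|\rho|$, with equality for the Cartan component.

\begin{lemm}\label{drift}
Choose a constituent $\nu$ of $\pi\rho$ with probability proportional to
$(\nu,\pi\rho)d(\nu)$. Then $\Prob(|\nu|<|\rho|)\leq\Prob(|\nu|>|\rho|)$. If
$|\pi|,|\rho|>0$, then $\Prob(|\nu|=0)<\Prob(|\nu|>|\rho|)$.
\end{lemm}

\pf Let $w$ be a highest weight unit vector of $\rho$. Let $(v_i)$ be an
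orthonormal basis of $\pi$, where $v_i$ has weight $\mu_i$ and eigenvalue $t_i$
for the Woronowicz matrix $Q_\pi$. The categorical partial trace over $\pi$ of
a projection $p\in\End(\pi\rho)$ is scalar. So the range of $p$ has probability
$d(\pi)^{-1}\sum_it_i^\epsilon\|p(v_i\otimes w)\|^2$, where $\epsilon=\pm1$ is
fixed by conventions. The vector $v_i\otimes w$ only meets constituents of height at
least $|\rho|+\langle\mu_i,h\rangle$. Therefore
$$\mathbb E\,\mathrm{sgn}(|\nu|-|\rho|)\geq
d(\pi)^{-1}\sum_it_i^\epsilon\,\mathrm{sgn}\langle\mu_i,h\rangle .$$
The isomorphic representation $\rho\otimes\pi$ gives the same bound with
$-\epsilon$. The longest element of the Weyl group shows that the two bounds are
opposite, which proves the first assertion. For the second, the trivial
representation occurs at most once, and the Cartan component has dimension
greater than $1$. \epf

We write $Z:\D\to y$, or $Z:\D\to\D'$, for an object with Lie subcategories
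specified at one or both ends. ``Reduced'' then means $\D$-reduced. If $Z$ is
simple, Lemma \ref{factor} gives $Z\cong\pi S$, with $\pi$ a $\D$-object and
$S:\D^\pi\to y$ reduced. The \emph{left height} of $Z$ is $a(Z)=|\pi|$, that is,
half the largest height in $(Z\bar Z)_\D$. Its \emph{right height} is
$b(Z)=a(\bar Z)$. An arbitrary object $X$ is called reduced if its constituents
are. Equivalently, $(\sigma X,X)=0$ for every non-trivial simple $\sigma\in\D$.

\begin{lemm}\label{goursat}
Let $N:\D\to y$ be simple and reduced, and let $\E$ be a tensor subcategory at
$y$ for which $\bar N$ is reduced. Suppose $(\sigma N,NE)\neq0$ for some
non-trivial simple $\sigma\in\D$ and some $E\in\E$. Then there are a fully faithful
unitary tensor functor $\phi:\D\to\E$ and natural unitaries
\begin{equation}\label{comm}
\sigma N\longrightarrow N\phi(\sigma),\qquad\sigma\in\D,
\end{equation}
compatible with tensor products.
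\end{lemm}

\pf By \eqref{ff} the functors $\sigma\mapsto\sigma N$ and $E\mapsto NE$ are
fully faithful. The $\sigma$ for which $\sigma N$ is isomorphic to some $NE$ are
closed under sums, subobjects and products. They are closed under conjugates since
$(\bar\sigma N,N\bar E)=(NE,\sigma N)$. They include a non-trivial simple object,
so they exhaust $\D$. A choice of unitaries \eqref{comm} now defines $\phi$ and its
tensor structure. \epf

Let $\D Z$ denote the set of constituents of the objects $\sigma Z$,
$\sigma\in\D$, up to isomorphism. For simple $Z$, these sets partition the simple
objects.

\begin{defi}
A link is a simple object $Z:\D\to\D'$ such that $\D Z=Z\D'$.
\end{defi}

A $\D$-object $\pi:\D\to\D^\pi$ is a link, and so is the object
$N:\D\to\phi(\D)$ of Lemma \ref{goursat}.

\begin{prop}\label{links}
Let $Z:\D\to\D'$ be simple.

\noindent
1) If $Z$ is a link, then $a(Z)=b(Z)$, and $Z\cong\pi N\cong N'\pi'$ with $N,N'$
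reduced links, $\pi$ a $\D$-object and $\bar\pi'$ a $\D'$-object. A reduced
link has unitaries \eqref{comm}, where $\phi$ is an equivalence between the Lie
subcategories at its ends.

\noindent
2) If $Z$ is not a link and $\rho$ is a $\D'$-object, then all constituents of
$Z\rho$ have left height $a(Z)$. The mirror statement holds for $b$.

\noindent
3) $Z$ is a link as soon as $Z\D'$ is covered by finitely many sets $\D Z_i$.
In particular, the constituents of a product of links are links.
\end{prop}

\pf Applying Lemma \ref{factor} on the left and then on the right, write
$Z\cong\pi C\beta$, where $C:\D_1\to\D_1'$, $\bar C$ and $C\beta$ are reduced.

Suppose that $(\sigma C,C\tau)=0$ for all non-trivial simple $\sigma\in\D_1$ and all
$\tau\in\D_1'$. For any $\D_1'$-object $\nu$ we get
$(\sigma C\nu,C\nu)=(\sigma C,C\nu\bar\nu)=0$, so $C\nu$ is reduced. This gives the
conclusion of 2), and its mirror follows in the same way. Thus $b$ is constant on
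$\D Z'$ for each $Z'\in Z\D'$, while it is unbounded on $Z\D'$. So there is no finite
covering as in 3), and $Z$ is not a link.

Otherwise Lemma \ref{goursat} gives $\phi:\D_1\to\D'_1$, which is an equivalence
because $\D_1'$ has no proper non-trivial tensor subcategory. Since $C\beta$ is
reduced, $\beta$ is invertible, and we absorb it in $C$. Then $Z=\pi C$ is a link.
From $(\phi(\sigma),\bar ZZ)=(\sigma C,\bar\pi\pi C)=(\sigma,\bar\pi\pi)$ we get
$b(Z)=|\pi|$. The second factorization comes from $\bar Z$. \epf

\begin{prop}\label{reduced}
Let $N:\D\to\D'$ be a reduced link and let $Z:\D'\to y$ be simple. All constituents
of $NZ$ have left height $a(Z)$.
\end{prop}

\pf We first show that a product $XY$ of two reduced links is reduced. Identify the
three Lie subcategories involved with $\Rep(K_q)$ through the functors $\phi$.
Then $X$ and $Y$ carry \emph{unitary half-braidings}: unitaries
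$c_\sigma:\sigma X\to X\sigma$, natural and multiplicative in $\sigma$. So do
$\bar X$ and $\bar Y$. Indeed, for simple $\sigma$ the mate of $c_\sigma^*$ is a map
between simple objects with the same $2$-norm, hence is unitary.

Consider a unitary half-braiding $c$ on an object $M$ of $\Rep(K_q)$. Up to the flip,
$c_\sigma=(\mathrm{id}\otimes\theta)(u^\sigma)$ for a $*$-representation $\theta$ of
$\mathcal O(K_q)$ on the finite-dimensional space of $M$.

\smallskip

\emph{The case $q<1$.} The representation $\theta$ factors through the Kac quotient
\cite{So}, so $c_\sigma$ carries $Q_\sigma\otimes1$ to $1\otimes Q_\sigma$. It also
intertwines the actions of $\Delta(e_i)=e_i\otimes1+k_i\otimes e_i$, where $e_i,k_i$
are the usual generators of the quantized enveloping algebra. Keeping the terms
which change the eigenvalue of $Q_\sigma$, we get
$c_\sigma(e_i\otimes1)=(k_i\otimes e_i)c_\sigma$. Taking norms gives
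$\|k_i|_M\|=1$ for all $i$. The weights of $M$ being Weyl invariant, $M$ is a
multiple of $\one$. This applies to the part of $XY\bar Y\bar X$ lying in
$\Rep(K_q)$, which inherits a half-braiding. Hence $XY$ is reduced.

\smallskip

\emph{The case $q=1$.} Now $\theta$ is supported on a finite conjugation invariant
subset of $K$, hence on the identity, so $c$ is the flip. Consider products $B,B'$ of
$X,Y,\bar X,\bar Y$ and of objects of the three copies of $\Rep(K)$, the latter
with the flip. Every morphism $B\to B'$ intertwines the half-braidings, because
its mate $\one\to B'\bar B$ lands in $\Rep(K)$.

We may therefore de-equivariantize, that is, pass to free modules over the regular
algebra $\mathcal O(K)$. (See \cite{Mu}; the construction uses only these
half-braidings.) We obtain a rigid $C^*$-$2$-category with simple units, whose
finite-dimensional morphism spaces are
$$\Hom^\sharp(B,B')=\bigoplus_{\sigma\in\hat K}\Hom(B,\sigma B')\otimes H_\sigma .$$
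The group $K$ acts on these spaces, preserving composition, tensor products and
adjoints, and its fixed points are the original morphisms. We know that
$\End^\sharp(X)=\End^\sharp(Y)=\mathbb C$, and must show that $K$ acts trivially on
$\End^\sharp(XY)$.

Let $\mathfrak g$ be the complexified Lie algebra of $K$. There is a unique
equivariant linear map $L_B:\mathfrak g\to\End^\sharp(B)$ implementing the action by
commutators, and it is a $*$-homomorphism of Lie algebras. Uniqueness gives
$L_Bv=vL_{B'}$ for every invariant isometry $v:B'\to B$. It also gives
$\mathrm{tr}_A(L_{AB})=L_B$, where $\mathrm{tr}_A$ is the normalized partial trace
over $A$. For $B$ ending where $Y$ starts, put
$$\omega_B=L_{BY}-L_B\otimes1,\qquad\text{so that}\quad
\mathrm{tr}_A(\omega_{AB})=\omega_B .$$
This is a Lie homomorphism into the commutant of $\End^\sharp(B)\otimes1$ in
$\End^\sharp(BY)$, whose matrix blocks have size at most $d(Y)$. So the self-adjoint
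operators $\omega_B(h)$ have integer eigenvalues, bounded independently of $B$.

Let $t$ be the largest of all these eigenvalues, attained for $B$, with spectral
projection $p$. The positive operator
$(1\otimes p)(t-\omega_{\bar BB}(h))(1\otimes p)$ is killed by
$\mathrm{tr}_{\bar B}$. Hence $\omega_{\bar BB}(h)(1\otimes p)=t(1\otimes p)$. On the
other hand, the duality map $r:\one\to\bar BB$ satisfies
$(r^*\otimes1)\omega_{\bar BB}=L_Y(r^*\otimes1)=0$. Since $(r^*\otimes1)(1\otimes p)$
is the mate of $p$, it is non-zero, and so $t=0$. Thus every $\omega_B$ vanishes, and
$L_{XY}=L_X\otimes1=0$.

\smallskip

\emph{The general statement.} Write $Z=\pi S$ with $S$ reduced. By Proposition
\ref{links}, $N\pi\cong\pi'N'$ with $|\pi'|=|\pi|$, so we may assume that $Z$ is
reduced. If $NZ$ is not, then $\tau Z\leq BZ$ for a non-trivial simple $\tau\in\D'$,
where $B=\bar NN$. As $\tau B\cong B\tau$, we get $\tau_kZ\leq B^kZ$, where $\tau_k$
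is the Cartan component of $\tau^k$. Hence $(\bar\tau_kB^k,Z\bar Z)\neq0$. By the
first part $B^k$ is reduced. So $Z\bar Z$ has a constituent of height $k|\tau|$ for
every $k$, which is absurd. \epf

\section{The neutral part}

Fix a class $\F$ of Lie subcategories, such that any Lie subcategory linked to a
member of $\F$ belongs to $\F$. One may take all Lie subcategories, or those linked
to a given one. From now on, Lie subcategories and Lie objects are those of $\F$.

The \emph{centralizer} $\Z(\D)$ consists of the reduced objects $\D\to\D$ which admit
a unitary half-braiding with $\D$.

\begin{lemm}\label{central}
1) $\Z(\D)$ is a tensor subcategory whose simple objects are reduced links. For every
reduced link $N:\D\to\D'$ we have $N\Z(\D')\bar N\subset\Z(\D)$.

\noindent
2) A simple object $U$ with $U\bar U\in\Z(\D)$ is a reduced link from $\D$ to some
Lie subcategory.
\end{lemm}

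\pf Let $B,B'\in\Z(\D)$. Their constituents are links by Proposition \ref{links}(3),
so $B'\bar B$ is reduced by Proposition \ref{reduced}. Thus $(B'\bar B)_\D$ is a
multiple of $\one$. A half-braiding on it consists of invertible matrices
$\theta_\sigma$ with $\theta_\nu=\theta_\sigma\theta_\tau$ for $\nu\leq\sigma\tau$.
These are trivial on the constituents of $\sigma\bar\sigma$, hence on all of $\D$. It
follows that every morphism $B\to B'$ intertwines the half-braidings. So $\Z(\D)$ is
closed under subobjects. The rest of 1) follows by composing the unitaries
\eqref{comm} and their mates.

In 2), the structure maps of the Q-system $U\bar U$ intertwine the half-braidings.
So $\sigma U$ is a left $U\bar U$-module, and $\alpha$-induction gives a unitary
tensor functor $\phi$ with $\sigma U\cong U\phi(\sigma)$. Since $U$ is reduced, $\phi$
is fully faithful. \epf

\begin{defi}
An object $R:y\to y'$ is neutral if none of the categories $\E^U$ contains a Lie
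subcategory, where $\E$ is generated by $R\bar R$. We say that $R$ crosses a reduced
simple object $S:\D\to y$ if $SR$ is not reduced.
\end{defi}

Let $\pi S'$ be a constituent of $SR$, with $S'$ reduced. Since $\bar\pi S$ is simple,
\begin{equation}\label{pump}
\bar\pi S\leq S'\bar R,\qquad \pi\bar\pi S\leq SR\bar R,\qquad
\text{and hence}\quad|\pi|<d(\pi)\leq d(R).
\end{equation}
In particular, if $R$ crosses $S$, then $\sigma S\leq SR\bar R$ for a non-trivial
simple $\sigma\in\D$.

\begin{lemm}\label{cross}
Suppose that $R$ crosses $S:\D\to y$, and that $R\bar R$ lies in a tensor subcategory
$\E$. Then $S\cong M\bar V$, where $V\bar V\in\E$ and $M$ is a reduced link from $\D$
to a Lie subcategory $\D_2\subset\E^V$.

If $R$ is a reduced link starting at $\D'$, we may moreover assume that $V$ is a
reduced link $\D'\to\D_3$ and that $\D_2\subset\Z(\D_3)$.
\end{lemm}

\pf Lemma \ref{factor} gives $\bar S\cong V\bar M$, with $\bar M$ reduced for $\E^V$.
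The object $M$ is reduced because $M\bar M\leq S\bar S$. From $\sigma S\leq SR\bar R$
we get $(\sigma M,M\bar VR\bar RV)\neq0$, and Lemma \ref{goursat} applies. For the
last assertion take $\E=\Z(\D')$ and use Lemma \ref{central}. \epf

\begin{prop}\label{neutral}
An object is neutral if and only if it crosses nothing. Neutral objects are closed
under sums, subobjects, products and conjugates, and include the invertible objects.
If $U\bar U$ is neutral, then so is $U$.
\end{prop}

\pf The objects which cross nothing have all the stated closure properties. For
conjugates and for the last property this follows from \eqref{pump}, and the others
are clear. So if $R$ crosses nothing, neither does any object of $\E^U$. Since a
non-trivial simple object of a Lie subcategory crosses $\one$, $R$ is neutral. The
converse is Lemma \ref{cross}. \epf

In particular neutral objects are reduced, and right multiplication by a neutral
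object preserves left heights. We call a simple object $T:\D\to y$ \emph{minimal} if
it is reduced for both $\D$ and $\Z(\D)$.

\begin{lemm}\label{minimal}
1) Every simple $Z:\D\to y$ has the form $\lambda T$, with $\lambda$ a link and $T$
minimal.

\noindent
2) If $T$ is minimal and $\lambda$ is a link, then $\lambda T$ is simple and
$a(\lambda T)=a(\lambda)$.

\noindent
3) A minimal $T$ can be written $T\cong UT_0$, where $U$ is neutral and $U\bar U$ is
the sum of the links in $T\bar T$.
\end{lemm}

\pf 1) Apply Lemma \ref{factor} repeatedly, to the current Lie subcategory or to its
centralizer. Each non-trivial step splits off a link and divides the dimension by at
least $\sqrt2$, so the process stops.

2) Write $\lambda=\pi N$. The object $NT$ is reduced, and it is simple because
$\bar NN$ lies in the centralizer.

3) Apply Lemma \ref{factor} to the tensor subcategory spanned by the links $\D\to\D$.
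A link $\lambda\leq T\bar T$ satisfies $\lambda T\cong T$ by 2), so it is invertible.
Hence $U$ is neutral. \epf

We put $m(T)=d(T_0)$. Note that if $S=NT$ with $N$ a reduced link, then $R$ crosses
$S$ if and only if it crosses $T$, by Proposition \ref{reduced}.

\section{The generation theorem}

\begin{theo}\label{generation}
Every simple object of $\mathbf C$ is contained in a product of neutral objects and
Lie objects.
\end{theo}

The theorem will follow by induction once we know that $m(T)$ is smaller than $d(R)$
by a fixed factor whenever $R$ crosses $T$. We first obtain a much weaker bound. This
allows an extremal argument, which in turn gives the required one.

For $T:\D\to y$ minimal, let $j(T)$ and $\kappa(T)$ be the largest values of $a$ and of
$a+b$ on the constituents of $T\bar T$. As $T\bar T$ is self-conjugate,
$\kappa(T)\leq2j(T)$.

\begin{lemm}\label{bound}
1) If $\sigma\in\D$ is simple, $|\sigma|>\kappa(T)$ and $\sigma T\leq TX$, then
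$m(T)^2d(\sigma)\leq d(X)$.

\noindent
2) There is a simple $\sigma_0\in\D$ with $|\sigma_0|=2j(T)$ and
$\sigma_0T\leq T\bar T_0T_0$.

\noindent
3) If $R$ crosses $T$, then $m(T)\leq F(d(R))$, where $F(t)=t^{t^2+1}$.
\end{lemm}

\pf 1) Let $Z,Z'$ be constituents of $T\bar T$ which are not links, and suppose that
$Z\sigma$ and $\sigma Z'$ have a common constituent $W$. Then $a(W)=a(Z)$ by
Proposition \ref{links}(2), and $W\leq\sigma Z'$ gives $|\sigma|\leq a(Z)+a(Z')$. In the
same way $|\sigma|\leq b(Z)+b(Z')$. Adding these contradicts $|\sigma|>\kappa(T)$. So
only links contribute to $(T\bar T\sigma,\sigma T\bar T)$, and
$$\dim\End(\bar T\sigma T)=(T\bar T\sigma,\sigma T\bar T)
=(U\bar U\sigma,\sigma U\bar U)=\dim\End(\bar U\sigma U).$$
The natural embedding of the last algebra in the first is therefore onto. Thus the
constituents of $\bar T\sigma T$ are the $\bar T_0\lambda T_0$, with $\lambda$ a
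constituent of $\bar U\sigma U$. Since $\sigma U$ is simple, $\sigma U\leq U\lambda$, so
$d(\lambda)\geq d(\sigma)$. Finally, one of the $\bar T_0\lambda T_0$ occurs in $X$.

2) As $\bar U$ is neutral, $T\bar T_0$ has a constituent of left height $j(T)$. Apply
\eqref{pump} and take the Cartan component.

3) Choose a non-trivial simple $\sigma$ with $\sigma T\leq TR\bar R$, and let $\sigma_1$
be the Cartan component of $\sigma_0\sigma$. Then
$\sigma_1T\leq T\bar T_0T_0R\bar R$ and $|\sigma_1|>\kappa(T)$. In 1) the factor $m(T)^2$
cancels, and we obtain
$$\kappa(T)<|\sigma_1|<d(\sigma_1)\leq d(R)^2.$$
Now let $k=\lceil d(R)^2\rceil$. Applying 1) to the Cartan component of $\sigma^k$ and to
$X=(R\bar R)^k$ gives $m(T)\leq d(R)^k$. \epf

Let $W:\D\to\D'$ be simple and not a link. Let $\Omega(W)$ be the class of constituents
of the objects $\lambda W\mu$, with $\lambda,\mu$ links. It contains no link. Write
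$W=\alpha S$ with $S$ reduced. We say that $W$ is \emph{stable} if no reduced link
starting at $\D'$ crosses $S$, and the same condition holds for $\bar W$.

\begin{lemm}\label{stable}
1) Let $W$ be stable, let $W'\in\Omega(W)$, and let $N_1,N_2$ be reduced links. All
constituents of $N_1W'N_2$ have the same left and right heights as $W'$.

\noindent
2) Let $T_1,T_2$ be minimal. A constituent $W$ of $T_1\bar T_2$ with $a(W),b(W)>0$ is not
a link, and is stable.
\end{lemm}

\pf 1) Write a link $\mu$ as $N\rho$, as in Proposition \ref{links}(1). The constituents
of $SN$ are reduced and are not links, so $S\mu$ is reduced. Now $W'=\alpha'S'$, where
$S'\leq N'S\mu$ for a reduced link $N'$ and a link $\mu$. Hence $S'N_2\leq N'S\mu N_2$
is reduced. Together with Proposition \ref{reduced}, this proves the claim for $a$.
The claim for $b$ is its mirror.

2) If $W$ were a link, we would have $WT_2\cong T_1$ and $a(W)=0$, by Lemma
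\ref{minimal}(2). Since $\bar\alpha T_1\leq ST_2$, the object $T_2$ crosses $S$. Suppose
that a reduced link also crosses $S$, and write $S=M\bar V$ as in Lemma \ref{cross}. For
a non-trivial simple $\tau\in\D_2$ we have $V\tau\bar V\in\Z(\D')$. Minimality of $T_2$
gives
$$(\tau\bar VT_2,\bar VT_2)=(V\tau\bar V,T_2\bar T_2)=(V\tau\bar V,\one)
=(\tau\bar V,\bar V),$$
which vanishes because $S$ is reduced. So $\bar VT_2$ is $\D_2$-reduced, and
$ST_2=M\bar VT_2$ is reduced, a contradiction. The same argument applies to $\bar W$.
\epf

\begin{prop}\label{behrstock}
Let $T_1,T_2$ be minimal objects ending at the same point. Every constituent $W$ of
$T_1\bar T_2$ satisfies $a(W)=0$ or $b(W)=0$.
\end{prop}

\pf Suppose that $W_0$ is a counterexample. Put $\Omega=\Omega(W_0)$ and
$R=\bar T_2:y\to y'$. A \emph{corner at $y$} is a triple $(S_1,S_2,W)$ such that
\begin{itemize}
\item $S_1,S_2$ are reduced simple objects from Lie subcategories to $y$, and $R$ crosses
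at least one of them;
\item $W\in\Omega$ is a constituent of $S_1\bar S_2$, with $a(W),b(W)>0$.
\end{itemize}
Corners at $y'$ are defined in the same way, using $\bar R$. The triple
$(T_1,T_2,W_0)$ is a corner.

\smallskip

\emph{The heights of corners are bounded.} Write $S_i=N_iT_i'$ with $T_i'$ minimal. By
Lemma \ref{stable}, some constituent of $T_1'\bar T_2'$ has the same heights as $W$. Say
that $S_1$ is crossed, so $m(T_1')\leq F(d(R))$. Write $T_1'=UT_0$ as in Lemma
\ref{minimal}. Then $T_2'\bar T_0$ has a constituent of left height $b(W)>0$. So
$b(W)<m(T_1')$ by \eqref{pump}, and $m(T_2')\leq F(m(T_1'))$ by Lemma \ref{bound}.
Similarly $a(W)<m(T_2')$.

Choose a corner $(S_1,S_2,W)$ whose heights $(a_0,b_0)$ are lexicographically maximal.
Exchanging $R$ and $\bar R$ if necessary, we assume that it is at $y$.

\smallskip

\emph{A random move from $y$ to $y'$.} Decompose $S_1R=\bigoplus_i\pi_iX_i$ and
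$S_2R=\bigoplus_l\rho_lY_l$ orthogonally into constituents, with $X_i,Y_l$ reduced.
Decomposing each $X_i\bar Y_l$ into constituents $W'$, we get
$$S_1R\bar R\bar S_2=\bigoplus_{i,l,W'}\pi_iW'\bar\rho_l .$$
Let $v:W\to S_1\bar S_2$ be an isometry, let $r_R:\one\to R\bar R$ be the normalized
standard duality map, and put $\xi=(1\otimes r_R\otimes1)v$. The squared norms of the
components of $\xi$ define a probability distribution on the triples $(i,l,W')$. It is
supported on those with $W'\in\Omega$. Put $a'=a(W')$ and $b'=b(W')$.

Write $W=\alpha S$ with $S$ reduced. We claim that each $i$ has positive probability, and
that, given $i$, the variable $a'$ is the height of a random constituent of
$\bar\pi_i\alpha$ in the sense of Lemma \ref{drift}.

Indeed, the mate $t_i:\bar\pi_iS_1\to X_i\bar R$ of the projection $S_1R\to\pi_iX_i$ is a
non-zero multiple of an isometry, since $\bar\pi_iS_1$ is simple. So is
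$g_i=(t_i\otimes1)(1\otimes v):\bar\pi_iW\to X_i\bar R\bar S_2$. The $i$-th component of
$\xi$ is a non-zero multiple of
$$(1_{\pi_i}\otimes g_i)(r_{\pi_i}\otimes1_W).$$
By Proposition \ref{links}(2), for $W'\in\Omega$ all constituents of $W'\bar\rho_l$ have
left height $a(W')$. So the projection corresponding to the event $a'=t$ pulls back,
under $g_i$, to the projection onto the part of $\bar\pi_iW$ of left height $t$.
Compressing by $r_{\pi_i}\otimes1$ gives the normalized trace of this projection, which
proves the claim. The mirror statement holds for $l$ and $b'$.

\smallskip

\emph{The contradiction.} If $a'\neq a_0$, then $\pi_i$ is not invertible, and $\bar R$
crosses $X_i$. Likewise, if $b'\neq b_0$, then $\bar R$ crosses $Y_l$. In either case
$(X_i,Y_l,W')$ is a corner, unless $a'b'=0$. By maximality, $a'>a_0$ forces $b'=0$, and
$b'>b_0$ forces $a'<a_0$. With Lemma \ref{drift} this gives
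$$\Prob(b'>b_0)\leq\Prob(a'<a_0)\leq\Prob(a'>a_0)\leq\Prob(b'=0).$$
If $R$ crosses $S_2$, this contradicts the strict inequality of Lemma \ref{drift}.
Otherwise $b'=b_0$ with probability one, so $\Prob(a'>a_0)=0$, and $R$ does not cross
$S_1$ either. This contradicts the definition of a corner. \epf

\subsection*{Proof of Theorem \ref{generation}}

Let $T$ be minimal. Proposition \ref{behrstock} gives $\kappa(T)=j(T)$. If this number were
positive, parts 1) and 2) of Lemma \ref{bound} would give
$m(T)^2d(\sigma_0)\leq m(T)^2$ with $\sigma_0$ non-trivial. Hence $\kappa(T)=0$. Part 1)
now shows that
$$m(T)\leq d(R)/\sqrt2\quad\text{whenever $R$ crosses $T$}.$$

We prove the theorem for a simple $R$ by induction on the integer part of
$\log_{\sqrt2}d(R)$. If $R$ is not neutral, it crosses a minimal $T=UT_0$. Then $TR$ has
a constituent $\lambda T'$, where $T'=U'T_0'$ is minimal and $\lambda=\pi N$, with $\pi$ a
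Lie object and $N$ a reduced link. Since $\bar\lambda T$ is simple, we also have
$\bar\lambda T\leq T'\bar R$, so $\bar R$ crosses $T'$. Multiplying the dimension
inequalities given by the two inclusions, we get $d(\lambda)\leq d(R)$. Finally
$$R\leq\bar T_0\,\bar U\,\pi\,N\,U'\,T_0' .$$
Here $U,U'$ are neutral, and $T_0,N,T_0'$ are simple of dimension at most $d(R)/\sqrt2$.
The induction hypothesis applies to them. \epf

\section{The presentation theorem}

A \emph{word} is a product of simple neutral objects and Lie objects. Its \emph{length}
is the number of Lie objects in it. A Lie object $\pi$ determines the Lie subcategories
at its ends, generated by $\pi\bar\pi$ and $\bar\pi\pi$. An \emph{elementary link} is a
reduced link which is either neutral or a Lie object (for another Lie subcategory).

\begin{lemm}\label{move}
Let $\pi:\D\to\D_1$ be a Lie object, and let $N$ be an elementary link starting at $\D_1$.
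Write $\pi N\cong N'\pi'$ as in Proposition \ref{links}. If $N$ is neutral, then so is
$N'$. If $N$ is a Lie object, then so is $N'$.
\end{lemm}

\pf The objects $\bar N'\pi$ and $\pi'\bar N$ are simple, with a non-zero morphism between
them. Hence
$$N'\bar N'\pi\cong N'\pi'\bar N\cong\pi N\bar N .$$
Suppose that $N$ is neutral and that $N'$ crosses $S$. By \eqref{pump} there is a
non-trivial simple $\sigma$ with
$\sigma^kS\pi\leq S(N'\bar N')^k\pi\cong S\pi(N\bar N)^k$ for all $k$. The left heights
on the right-hand side are those of $S\pi$, while those on the left-hand side are
unbounded. So $N'$ is neutral.

Suppose that $N\bar N$ generates a Lie subcategory $\D''\subset\Z(\D_1)$. Then $\bar\pi$ is
$\D''$-reduced and $\pi$ is $\Z(\D)$-reduced. Lemma \ref{goursat}, applied to $\bar\pi$,
gives $\phi:\D''\to\Z(\D)$ with $N'\bar N'\cong\phi(N\bar N)$. So $N'$ is a Lie object.
\epf

\begin{theo}\label{presentation}
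Every morphism between words is obtained, by linear combinations, compositions, tensor
products and adjoints, from identities and the following morphisms:

\noindent
(i) morphisms between words of length zero;

\noindent
(ii) morphisms $\nu\to\pi\rho$, where $\pi$ is a $\D$-object, $\rho$ is a $\D^\pi$-object
and $\nu$ is simple;

\noindent
(iii) the commutation isomorphisms $\pi N\to N'\pi'$ of Lemma \ref{move}.
\end{theo}

Using (i), we need only consider words $E_0\pi_1E_1\cdots\pi_lE_l$, with $E_i$ simple
and neutral. Such a word can sometimes be \emph{shortened}. Let $\pi,\rho$ be Lie objects,
and let $t$ be a product of elementary links leading from the end of $\pi$ to the
beginning of $\rho$. By (iii), $\pi t\rho\cong t'\pi'\rho$, where $t'$ has the same length
as $t$. By (ii), $\pi'\rho$ is a sum of Lie objects and invertible objects. So $\pi t\rho$
is a sum of shorter words.

\begin{lemm}\label{words}
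Let $R$ be simple, and let $E_0\pi_1E_1\cdots\pi_lE_l$ be a shortest word containing it,
with $\pi_i:\D_i\to\D_i'$.

\noindent
1) If $l\geq1$, then $R$ crosses $\bar E_0$, regarded as starting at $\D_1$.

\noindent
2) If $R$ is a reduced link, it is contained in a product of elementary links which has
length at most $l$ and joins the same Lie subcategories.
\end{lemm}

\pf We use induction on $l$, the case $l=0$ being trivial.

1) Put $Z_1=E_1$, and choose constituents $Z_i\leq Z_{i-1}\pi_iE_i$ with
$R\leq E_0\pi_1Z_l$. They all start at $\D_1'$. If $Z_{i-1}$ is reduced and is not a link
to $\D_i$, then $Z_i$ is reduced. So the first $Z_{i-1}$ which is a link to $\D_i$, if any,
is reduced. By induction it can be replaced by a product of elementary links of length at
most $i-2$. The word can then be shortened, which is impossible. Hence $Z_l$ is reduced,
and $\pi_1Z_l\leq\bar E_0R$ proves the claim.

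2) By 1) and Lemma \ref{cross}, $E_0\cong V\bar M$. Here $V$ is a reduced link from the
source of $R$ to some $\D$, and $M$ is a reduced link from $\D_1$ to some
$\D''\subset\Z(\D)$. Both are neutral, since $V\bar V\leq E_0\bar E_0$ and
$M\leq\bar E_0V$. The conjugate of Lemma \ref{move} gives $\bar M\pi_1\cong\pi M'$, with
$\pi$ a $\D''$-object and $M'$ neutral. By Lemma \ref{central}(2), $\pi$ is an elementary
link starting at $\D$. Now $R\leq V\pi R_1$ for a constituent $R_1$ of $M'Z_l$. Since
$R_1\leq\bar\pi\bar VR$, it is a reduced link. It lies in a word of length $l-1$, and the
induction hypothesis applies. \epf

\subsection*{Proof of Theorem \ref{presentation}}

Call a morphism \emph{generated} if it is of the stated form. Duality maps are generated.
It is therefore enough to treat $\Hom(\one,w)$, and we may rotate $w$ cyclically. We use
induction on the length $k$ of $w$, the case $k=0$ being (i).

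Let $w=\pi_1E_1\cdots\pi_kE_k$, with $\pi_i:\D_i\to\D_i'$ and indices modulo $k$. Suppose
that $\xi\in\Hom(\one,w)$ is non-zero and orthogonal to all generated morphisms. For
$i<j<i+k$, consider the segment
$$s_{ij}=E_i\pi_{i+1}\cdots E_{j-1}:\D_i'\longrightarrow\D_j .$$
Call $(i,j)$ \emph{active} if the projection onto the links in $s_{ij}$ does not kill the
suitably rotated $\xi$. If no $(i,j')$ with $j'<j$ is active, then $\xi$ is supported on
the reduced part of $s_{ij}$, by Proposition \ref{links}(2) and induction on $j$.

If no pair were active, $\xi$ would be supported on constituents of $w$ of left height
$|\pi_1|>0$, which is impossible. Moreover, if $(i,j)$ is active, then so is $(j,i+k)$:
when $\one\leq\pi_iZ\pi_jZ'$ with $Z$ a link and $Z'$ simple, $Z'$ is a link too.

Choose an active pair with $j-i$ minimal. The length $l$ of $s_{ij}$ satisfies $2l<k$, and
$\xi$ has a non-zero component on a reduced link in $s_{ij}$. By Lemma \ref{words}, there
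are a product $t$ of elementary links, of length at most $l$, and a morphism
$s_{ij}\to t$ which does not kill $\xi$. This morphism is generated, by the induction
hypothesis. Shortening $\pi_it\pi_j$, we obtain a generated morphism $g$ from $w$ to a
shorter word, with $g\xi\neq0$. By induction $g\xi$ is generated, and hence so is
$g^*g\xi$. But $g^*g\xi$ is not orthogonal to $\xi$, a contradiction. \epf

\section{Application to extensions of compact quantum groups}

When the reduced links are neutral, the decomposition is an amalgamated free product.

\begin{lemm}\label{free}
Let $\D_1,\dots,\D_r$ be Lie subcategories at distinct points. Assume that every member of
$\F$ is the target of a reduced link from some $\D_i$, and that all reduced links
$\D_i\to\D_i$ are neutral.

\noindent
1) Every simple object between these points is contained in a product of neutral objects
between these points and links between the $\D_i$.

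\noindent
2) Let $k\geq1$, let $\lambda_1,\dots,\lambda_k$ be non-reduced links, and let
$E_0,\dots,E_k$ be simple neutral objects, of which $E_1,\dots,E_{k-1}$ are not links.
Then $E_0\lambda_1E_1\cdots\lambda_kE_k$ has no neutral constituent.
\end{lemm}

\pf A reduced link $M$ starting at $\D_i$ is neutral, because $M\bar M$ is. Any reduced
link $N$ is contained in $\bar M(MN)$ for such an $M$, so it is neutral too. Similarly,
any Lie object $\rho$ is contained in some $\bar M(M\rho\bar M')M'$, where the middle
factor is a sum of links between the $\D_i$. Thus 1) follows from Theorem
\ref{generation}.

For 2) we use induction on $k$. Write $\lambda_i=\pi_iN_i$, and let $R$ be a constituent
of the product. Choose constituents $Z_1\leq N_1E_1$ and $Z_i\leq Z_{i-1}\lambda_iE_i$ with
$R\leq E_0\pi_1Z_k$. The object $Z_1$ is neutral, and it is not a link if $k>1$. If
$Z_{i-1}$ is reduced and is not a link, then $Z_i$ is reduced. It is not neutral, by the
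induction hypothesis, so it is not a link. Hence $Z_k$ is reduced, and
$\pi_1Z_k\leq\bar E_0R$ shows that $R$ is not neutral. \epf

Let $\A$ be a CQG algebra, with corepresentation category $\C$. Let $\mathcal B\subset\A$
be a Hopf $*$-subalgebra monoidally equivalent to $\mathcal O(O_n^+)$, $n\geq2$, or to
$\mathcal O(\tilde K_q)$, with $\tilde K$ simple and simply connected and $0<q\leq1$. The
objects $V\bar V$, for $V$ an irreducible corepresentation of $\mathcal B$, generate a Lie
subcategory $\D$. Take for $\F$ the Lie subcategories linked to $\D$.

The coefficients of the links $\D\to\D$, of the reduced ones, and of the neutral
corepresentations span three Hopf $*$-subalgebras of $\A$. We denote them by
$\mathcal L$, $\mathcal N$ and $\A_0$. The \emph{normalizer} $\mathcal L$, which contains
$\mathcal B$, and the algebra $\mathcal N$ can be read off from the fusion rules.

\begin{theo}\label{amalgam}
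Assume that $\mathcal N\subset\A_0$, which holds for instance if $\mathcal N$ is
finite-dimensional or cocommutative. Then
$$\A\cong\mathcal L*_{\mathcal N}\A_0 .$$
In particular, $\mathcal B$ is a free factor of $\A$ if and only if
$\mathcal L=\mathcal B$.
\end{theo}

\pf All connected Q-systems over $\mathcal B$ have the form $V\bar V$; see \cite{Vo} for
$O_n^+$. So every $\D$-object is $Vg$ with $g$ invertible. Every link starting at $\D$ is
then $VN$ with $N$ a reduced link, and Lemma \ref{free} applies with $r=1$. By its first
part, the canonical morphism of CQG algebras
$\Phi:\mathcal L*_{\mathcal N}\A_0\to\A$ is onto.

The source of $\Phi$ is spanned by $\A_0$ and by the coefficient coalgebras of the products
in the second part. Let $\varphi$ be the Haar state of $\A$. Then $\varphi\circ\Phi$ is
invariant on $\A_0$ and vanishes on these coalgebras. So it is the Haar state of the
source. As Haar states are faithful, $\Phi$ is injective.

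If $\mathcal L=\mathcal B$, then $\mathcal N=\mathbb C$ and $\A\cong\mathcal B*\A_0$. The
converse follows from the fusion rules of a free product \cite{W}. \epf

When $\D\simeq\Rep(SO_q(3))$, Proposition \ref{links} shows that an irreducible $v$ is a
link if and only if it commutes, in the fusion ring, with the spin one object. For $O_n^+$
this gives the alternative stated in the introduction.

\medskip

We turn to the quantum permutation group. Suppose that $\A$ contains $\mathcal O(S_n^+)$,
$n\geq4$, as a Hopf $*$-subalgebra, with fundamental corepresentation $u$. Let $x$ be the
base point of $\mathbf C$, let $y$ be the point given by the Q-system $\mathbb C^n$, and let
$\pi:x\to y$ satisfy $\pi\bar\pi=u$. The constituents of the alternating products of $\pi$
and $\bar\pi$ are the \emph{Temperley--Lieb objects}. Take for $\F$ the Lie subcategories
linked to $\D=\Rep(S_n^+)$. Let $\A_0$ be spanned by the coefficients of the neutral
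objects at $x$, and let $\E$ be the category of neutral objects at $y$.

\begin{theo}\label{wreath}
Assume that every irreducible corepresentation $v$ of $\A$ with
$u\otimes v\cong v\otimes u$ comes from $S_n^+$. Consider the alternating products of
non-unit Temperley--Lieb objects and non-unit simple neutral objects, between the points
$x,y$. They are simple and pairwise non-isomorphic, and with the units they exhaust the
simple objects between these points.

If no simple neutral object joins $x$ to $y$, then $\A\cong\A_0*\mathcal W$, where
$\mathcal W$ is generated by the coefficients of the corepresentations $\pi E\bar\pi$,
$E\in\E$.
\end{theo}

The corepresentation category of $\mathcal W$ is thus the free wreath product of $\E$ by
$S_n^+$, as described in \cite{LT,FP,TW}. If $\E$ is the corepresentation category of a CQG
algebra $\mathcal H$, that description says that $\mathcal W$ is monoidally equivalent to
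Bichon's $\mathcal H*_{\rm w}\mathcal O(S_n^+)$. Neutral objects joining $x$ to $y$ play
the part of stable letters in an HNN extension.

\medskip

\pf By assumption, the links $\D\to\D$ lie in $\D$. Multiplying by $\pi$ or $\bar\pi$, we
see that the links among $\D$ and $\D^\pi$ are the Temperley--Lieb objects. Only the units
are reduced. Every $\D$-object is a Temperley--Lieb object times an invertible object, so
Lemma \ref{free} applies to $\D$ and $\D^\pi$.

It shows that the two families generate, and that no alternating product contains a unit.
The first assertion follows, as for any free product, by Frobenius reciprocity and
induction on the number of factors. Under the last hypothesis, the irreducible
corepresentations of $\mathcal W$ are the products $x\to x$ with no neutral factor at $x$.
The Haar state argument of Theorem \ref{amalgam} then gives $\A\cong\A_0*\mathcal W$.
\epf

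Free wreath products act imprimitively, and our last result shows that extensions of
$S_n^+$ must do so. A connected Q-system is \emph{primitive} if its only sub-Q-systems are
$\one$ and itself. For a transitive quantum subgroup of $S_N^+$, the Q-system $\mathbb C^N$
is primitive exactly when there is no non-trivial invariant partition.

\begin{theo}\label{primitive}
If $\C$ is generated by a primitive Q-system and contains a Lie subcategory $\D_0$, then
$\C=\D_0$. In particular $S_n^+$, $n\geq4$, is not a proper quotient of a primitive quantum
permutation group.
\end{theo}

\pf Take for $\F$ all Lie subcategories, and write the Q-system as $R\bar R$, at the base
point $x$. Its part in any tensor subcategory is either $\one$ or the whole. Since $R$ is
not neutral, the neutral part is $\one$. By Lemma \ref{words}(1), $R$ crosses a neutral
simple object. Hence it crosses the minimal factor $T:\D\to x$ of that object, which is
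neutral too. So $TR$ is simple, and $TR=\pi Z$ with $\pi$ a Lie object and $Z$ reduced.

Let $W$ be a constituent of $T\bar T$ which is not a link. It is neutral, so
$a(W)=b(W)=0$. Since $TR\leq WTR$, the objects $Z\bar Z$ and $\bar\pi W\pi$ have a common
constituent, both of whose heights equal $|\pi|$. Writing $Z=NT'$ with $T'$ minimal, we see
from Lemma \ref{stable}(1) and Proposition \ref{behrstock} that $W$ is not stable.

Lemma \ref{cross}, applied to $W$ or $\bar W$, now gives $W\cong M_1\bar M_2$. Here the
$M_i:\D\to\D_i$ are reduced links, and the objects of $\D_1$ commute with those of $\D_2$.
As $T\leq WT$, the simple objects $\bar M_1T$ and $\bar M_2T$ are isomorphic. For
$\sigma\in\D$ we therefore have
$$W\sigma T\cong M_1\sigma_2\bar M_2T\cong(M_1\sigma_2\bar M_1)T$$
with $\sigma_2\in\D_2$, and $M_1\sigma_2\bar M_1$ is a sum of links.

Let $\mathcal P$ be the tensor subcategory generated by the $\bar T\sigma T$. Let $\Theta$
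be the class of objects $\lambda T:\D'\to x$, with $\lambda$ a link. We have shown that
$\Theta$ is closed under right multiplication by $\mathcal P$ and passage to constituents.
By \eqref{pump}, $(R\bar R)_{\mathcal P}\neq\one$, so $\mathcal P=\C$.

A non-trivial simple object of $\D_0$ crosses $\one:\D_0\to x$, and lies in a product of
objects $\bar T\sigma T$. As $T$ is neutral, there are a reduced simple $S:\D_0\to x$ and
a $\sigma\in\D$ such that $S\bar T\sigma$ is not reduced. By Proposition \ref{links}(2),
$S\bar T$ contains a link, so $S\in\Theta$. Since $\one\leq S\bar S$, the object
$\one:\D_0\to x$ belongs to $\Theta$, and is therefore crossed by $R$. Thus
$(R\bar R)_{\D_0}\neq\one$, and $R\bar R\in\D_0$. \epf

\end{document}
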